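\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label={\upshape (\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cI}{\mathcal I}

\begin{document}
\title{Spanning subdivisions from an arbitrary spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study spanning subdivisions in $(n,d,\lambda)$-graphs with $\lambda\le(1-\gamma)d$, where $\gamma>0$ is an arbitrary constant and $d$ is at least a constant depending on $\gamma$. For some $c,K>0$ depending only on $\gamma$, we prove that every such graph has the following properties.
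\begin{enumerate}
\item It contains a spanning nearly-balanced subdivision of $K_t$ for all $2\le t\le c\min\{d,\sqrt{n/\log n}\}$. Lee, Pavez-Sign\'e and Petrov conjectured this under the stronger assumption that $d/\lambda$ is large.
\item It contains every $n$-vertex subdivision of maximum degree at most $cd$ whose branch paths have length at least $K\log n\,(\log\log n)^{30}$. If $d\ge(\log n)^K$, then length $K\log n$ suffices.
\item It can be covered by disjoint paths with such prescribed lengths and with prescribed endpoints, provided that no vertex is adjacent to more than $cd$ of the endpoints.
\end{enumerate}
\end{abstract}

\section{Introduction}

A \emph{subdivision} of a graph $H$ arises when the edges of $H$ are replaced by internally disjoint paths, called \emph{branch paths}. It is \emph{nearly-balanced} if the lengths of these paths differ by at most one. Mader~\cite{Mader} showed that large average degree forces a $K_t$-subdivision, and the correct order $t^2$ of the required degree was found by Bollob\'as and Thomason~\cite{BT} and by Koml\'os and Szemer\'edi~\cite{KS}. Controlling the lengths is harder, and it was only much later that Liu and Montgomery~\cite{LM} obtained branch paths of equal length.

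Here we want to control the lengths while also using every vertex of the host graph. Already for $K_3$ this asks for a Hamilton cycle, so density alone is not enough. Pavez-Sign\'e~\cite{PS} found spanning nearly-balanced clique subdivisions under a Dirac-type condition. Our aim is to show that in regular graphs, even those of constant degree, any fixed spectral gap is sufficient.

\subsection{Graphs with a spectral gap}

An \emph{$(n,d,\lambda)$-graph} is a $d$-regular graph on $n$ vertices whose adjacency eigenvalues, apart from the largest, lie in $[-\lambda,\lambda]$. Most results on spanning subgraphs of these graphs assume that $d/\lambda$ is large. A large constant ratio forces a Hamilton cycle, by a theorem of Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov~\cite{DMMPS}, and it forces all spanning trees of bounded degree, by a recent theorem of Chen and Zhang~\cite{CZ}. Lee, Pavez-Sign\'e and Petrov~\cite{LPP} showed that it forces a spanning $K_t$-subdivision for $t\le c\min\{d,\sqrt{n/\log n}\}$. They could make the subdivision nearly-balanced when $d/\lambda\ge C\log^3n$, and conjectured that a large constant ratio is enough for this as well~\cite[Conjecture~1.3]{LPP}.

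Much less is known if we only assume $\lambda\le(1-\gamma)d$. A set $S$ may then have just $O(\gamma|S|)$ neighbours outside itself, and two sets of nearly $n/2$ vertices may have no edge between them, so the expansion properties behind~\cite{DMMPS,LPP} fail. Letzter, Methuku and Sudakov~\cite{LMS} found nearly spanning subdivisions in weak expanders of polylogarithmic degree. Brada\v{c} and Janzer~\cite{BJ} proved Hamiltonicity when $d\ge(\gamma^{-1}\log n)^{10^9}$, and also obtained spanning $K_t$-subdivisions for fixed $t$. M\"uyesser~\cite{Muy} lowered the degree needed for Hamiltonicity to $O(\gamma^{-6}\log^3n)$. He also recorded the folklore conjecture that a constant degree $d_0(\gamma)$ should be enough.

Our first result gives the conclusion of the first conjecture under the hypothesis of the second, and so implies both.

\begin{theorem}\label{thm:clique}
For every $\gamma\in(0,1)$ there are $c,d_0>0$ with the following property. Every $(n,d,\lambda)$-graph with $d\ge d_0$ and $\lambda\le(1-\gamma)d$ contains a spanning nearly-balanced $K_t$-subdivision for all $2\le t\le c\min\{d,\sqrt{n/\log n}\}$.
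\end{theorem}

Some gap is needed at both ends of the spectrum, since a regular graph may be disconnected, and $K_{d,d}$ has no spanning $K_5$-subdivision. By Cheeger-type inequalities, the hypothesis holds for all regular edge expanders of large degree that are far from bipartite (see~\cite{BJ,Muy}).

\subsection{Prescribed lengths and endpoints}

Neither the clique nor the equality of the lengths is essential. Put
\[
\ell_K(n,d)=\begin{cases}K\log n&\text{if }d\ge(\log n)^K,\\ K\log n\,(\log\log n)^{30}&\text{otherwise.}\end{cases}
\]

\begin{theorem}\label{thm:subdivision}
For every $\gamma\in(0,1)$ there is $K>0$ with the following property. Let $G$ be an $(n,d,\lambda)$-graph with $d\ge K$ and $\lambda\le(1-\gamma)d$. Let $H$ be a multigraph, possibly with loops, whose degrees lie between $1$ and $d/K$. Then $G$ contains every $n$-vertex subdivision of $H$ whose branch paths all have length at least $\ell_K(n,d)$.
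\end{theorem}

Taking $H$ to be a collection of loops, we see that $G$ contains every cycle factor of girth at least $\ell_K(n,d)=(\log n)^{1+o(1)}$. The exponent $1$ cannot be lowered, as there are expanders of logarithmic girth.

Both theorems come from a linking theorem, which is our main technical result. Call a set $X$ of vertices in a $d$-regular graph \emph{$p$-sparse} if every vertex has at most $pd$ neighbours in $X$.

\begin{theorem}\label{thm:link}
For every $\gamma\in(0,1)$ there is $K>0$ with the following property. Let $G$ be an $(n,d,\lambda)$-graph with $d\ge K$ and $\lambda\le(1-\gamma)d$, and let $T\subset V(G)$ be $(1/K)$-sparse. Let $(a_i,b_i)$ be disjoint pairs of distinct vertices of $T$, and let $\ell_i\ge\ell_K(n,d)$ be integers with $\sum_i(\ell_i-1)=n-|T|$. Then there are $(a_i,b_i)$-paths of lengths $\ell_i$ whose interiors partition $V(G)\setminus T$.
\end{theorem}

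Blow-ups of bounded degree expanders have diameter $\Omega(\log n)$ when $d\le n^{0.99}$. In this range the bound on the lengths is therefore optimal up to a constant if $d\ge(\log n)^K$, and up to a power of $\log\log n$ otherwise. For comparison, the sorting networks of Hyde, Morrison, M\"uyesser and Pavez-Sign\'e~\cite{HMMP}, used in~\cite{LPP}, need paths of length $\Omega(\log^3n)$ and strong expansion. Linkages of optimal length in $G(n,p)$ were obtained by Cohen Antonir, Lichev and Zhukovskii~\cite{CLZ}.

The proof is an iterative absorption argument, in the spirit of~\cite{KKO}. We cover most of the graph by paths, join these through a small reservoir, and repeat with whatever is left of the reservoir. Once the leftover has $n/\log^5n$ vertices, we absorb it using Montgomery's template~\cite{Mon}. If the degree is polylogarithmic, the reservoirs can be random sets. If it is constant, random sets of small density are almost edgeless, and this is the main difficulty. We then build each reservoir as a small expanding minor. The same kind of minor also provides a family of flexible perfect matchings, which sweep the unused part of the reservoir into a few long paths.

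\section{Preliminaries}

We write $|H|$ and $e(H)$ for the numbers of vertices and edges of a graph $H$, $d(v,U)$ for the number of neighbours of $v$ in $U$, and $\Gamma(U)$ for the set of vertices with a neighbour in $U$. The length of a path is its number of edges. A graph is \emph{$m$-joined} if any two disjoint sets of $m$ vertices are joined by an edge. Norms are Euclidean norms or the corresponding operator norms, unless marked otherwise. Rounding is ignored where it plays no role.

From now until Section~\ref{sec:deduce}, we fix $\gamma$, put $D=500$ and $C=10^4D$, and choose constants
\[
1/K\ll\eta\ll\eps\ll\rho\ll\beta\ll1/r\ll1/\Delta\ll\gamma,1/C,
\]
where $\Delta$ and $r$ are integers and $r$ is odd. Constants in $O(\cdot)$ may depend on $\gamma$, $\Delta$ and $r$ only. We let $G$ be an $(n,d,\lambda)$-graph with $d\ge K$ and $\lambda\le(1-\gamma)d$, so in particular $n$ is large. Let $P$ be its adjacency matrix divided by $d$, and let $P_0=P-\frac1n\one\one^{\mathsf T}$, so that $\|P_0\|\le1-\gamma$. Put $L=\lceil10r\log n\rceil$. Note that a $p$-sparse set has at most $pn$ vertices.

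\subsection{Probabilistic tools}

Besides the inequalities of Chernoff and Hoeffding, we need the following form of the local lemma.

\begin{lemma}\label{lem:lll}
Let $0<x\le1/2$. Consider finitely many events, where each event $E$ is determined by $v(E)\ge1$ members of a family of independent random variables. Suppose that, for each variable, the sum of $\mathbb P(E)e^{2xv(E)}$ over the events involving it is at most $x$. Then with positive probability none of the events occurs.
\end{lemma}

\begin{proof}
Put $x_E=\mathbb P(E)e^{2xv(E)}\le1/2$. The product of $1-x_{E'}$ over the events $E'$ sharing a variable with $E$ is at least $e^{-2xv(E)}$, so the general Lov\'asz local lemma applies.
\end{proof}

\subsection{Pseudorandom properties of $(n,d,\lambda)$-graphs}

At polylogarithmic degree, random vertex sets inherit spectral gaps~\cite{FHMV,Muy}. We need a version for constant degree. We use the following result of Bilu and Linial, and also their idea of applying the local lemma to connected sets.

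\begin{lemma}[{\cite[Lemma~3.3]{BL}}]\label{lem:BL}
Let $0<\alpha\le1/2$. Let $M$ be a real symmetric matrix with zero diagonal whose rows have $\ell_1$-norm at most $1$. If $|\one_X^{\mathsf T}M\one_Y|\le\alpha\sqrt{|X||Y|}$ for all disjoint sets $X,Y$, then $\|M\|=O(\alpha\log(1/\alpha))$.
\end{lemma}

\begin{lemma}\label{lem:cells}
Let $T$ be $(1/K)$-sparse and let $k=\lfloor d^{1/40}\rfloor$. Then $V(G)\setminus T$ can be partitioned into $k$ \emph{cells} so that the following holds, where a union of $pk$ cells is called a \emph{block of density $p$}.
\begin{enumerate}[label=\upshape\textbf{A\arabic*}]
\item\label{A1} If $U$ is a block of density $p$, then $d(v,U)=(1\pm\eps)pd$ for all $v\in V(G)$. Hence $|U|=(1\pm\eps)pn$.
\item\label{A2} If $U,U'$ are blocks of densities $p,p'\ge d^{-1/200}$, then $\|P_0[U,U']\|\le(1-\gamma/2)\sqrt{pp'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
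Colour the vertices of $G$ independently and uniformly with $k$ colours. The cells will be the colour classes with $T$ removed. For a colour $i$, let $\xi_i(v)=\one[v\text{ has colour }i]-1/k$. For a set $Y$, let $g_Y=\min\{1,\sqrt d\,P\one_Y\}$, taken coordinatewise. Call $Y$ \emph{linked} if it is connected in the graph joining any two vertices that have a common neighbour.

There are two kinds of bad event. The first is that, for some vertex $v$ and colour $i$, the number of neighbours of $v$ outside $T$ with colour $i$ differs from its mean by more than $d^{3/4}$. Each such event has probability at most $2e^{-2\sqrt d}$. The second is that, for some linked set $Y$ and colour $i$, the inequality
\begin{equation}\label{eq:linked}
\Big|\sum_v\xi_i(v)g_Y(v)^2\Big|\le d^{3/8}|Y|
\end{equation}
fails. As $\sum_vg_Y(v)^4\le\sqrt d\,|Y|$, Hoeffding's inequality bounds the probability of this by $2e^{-2d^{1/4}|Y|}$. The event involves at most $d|Y|$ vertices, and each vertex is involved in at most $kd(ed^2)^y$ such events with $|Y|=y$. By Lemma~\ref{lem:lll} with $x=1/d$, some colouring avoids all bad events. This gives~\ref{A1}. Moreover, \eqref{eq:linked} then holds for every set $Y$, because the linked components of $Y$ have disjoint neighbourhoods.

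Let $M=P\operatorname{diag}(\xi_i)P$. Given a set $X$, put $f=P\one_X$, and form $Y\subset X$ by keeping each vertex independently with probability $d^{-1/2}$. Since $0\le f\le1$, we have $\|f\|^2\le|X|$ and $\mathbb E\|g_Y-f\|^2\le\sum_vf(v)/\sqrt d=|X|/\sqrt d$. Therefore
\[
\mathbb E\sum_v|g_Y(v)^2-f(v)^2|\le\mathbb E\big(\|g_Y-f\|^2+2\|f\|\|g_Y-f\|\big)\le3d^{-1/4}|X|.
\]
Taking expectations in~\eqref{eq:linked}, we obtain $|\one_X^{\mathsf T}M\one_X|=|\sum_v\xi_i(v)f(v)^2|\le2d^{-1/8}|X|$.

For disjoint sets $X,X'$, polarisation now gives $|\one_X^{\mathsf T}M\one_{X'}|\le4d^{-1/8}\max\{|X|,|X'|\}$. The rows of $M$ have $\ell_1$-norm at most $1$, so this quantity is also at most $\min\{|X|,|X'|\}$. Hence it is at most $2d^{-1/16}\sqrt{|X||X'|}$. The diagonal entries of $M$ are at most $1/d$ in absolute value, so Lemma~\ref{lem:BL} yields $\|M\|\le d^{-1/20}$.

Let $E$ be the coordinate projection onto a union of $pk$ colour classes. Summing over its colours gives $\|P(E-pI)P\|\le\tau^3$, where $\tau=d^{-1/120}$. Let $Q$ be the projection onto the eigenspaces of $P$ whose eigenvalues have absolute value at least $\tau$. Then $\|Q(E-pI)Q\|\le\tau$, so $\|EQ\|^2\le p+\tau$. Also $\|P_0-QP_0Q\|\le\tau$. For two such projections we conclude that
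\[
\|EP_0E'\|\le(1-\gamma)\sqrt{(p+\tau)(p'+\tau)}+\tau,
\]
which implies~\ref{A2}.
\end{proof}

We fix the set $T$ of Theorem~\ref{thm:link} and a partition into cells as above.

\begin{lemma}\label{lem:mixing}
Let $U,U'$ be disjoint blocks of density $p\ge d^{-1/200}$. If $X\subset U$ and $Y\subset U'$ each have at most $x\le0.6pn$ vertices, then $e(X,Y)\le(1-\gamma/6)pdx$.
\end{lemma}

\begin{proof}
We may assume that $|X|=|Y|=x$. Write $\one_X=\sigma\one_U+f$ and $\one_Y=\sigma'\one_{U'}+g$, where $f$ and $g$ have sum zero. Both $\sigma$ and $\sigma'$ equal $x/(pn)\pm O(\eps)$. By~\ref{A1} and~\ref{A2},
\[
\frac{e(X,Y)}d=\sigma\one_U^{\mathsf T}P\one_Y+\sigma'f^{\mathsf T}P\one_{U'}+f^{\mathsf T}P_0g\le px\big(\sigma+(1-\gamma/2)(1-\sigma)+O(\eps)\big).
\]
The right-hand side is at most $px(1-\gamma/5+O(\eps))$.
\end{proof}

\subsection{The extendability method}

This method goes back to Friedman and Pippenger~\cite{FP}. We follow Montgomery~\cite{Mon}; see also~\cite{DKN}. It cannot be applied to $G$ itself, so we will use it in auxiliary graphs.

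\begin{definition}
A subgraph $S$ of $H$ with maximum degree at most $D$ is \emph{$(D,m)$-extendable} if every set $U\subset V(H)$ with $|U|\le2m$ satisfies
\[
|\Gamma(U)\setminus V(S)|\ge(D-1)|U|-\sum_{u\in U\cap V(S)}(d_S(u)-1).
\]
We call $(H,S)$ an \emph{$m$-state} if $H$ is $m$-joined, $|H|\ge100Dm$, and $S$ is a $(D,m)$-extendable subgraph with $|S|\le10m$.
\end{definition}

Directly from the definition, extendability survives the deletion of a leaf, and the addition of an edge of $H$ between two vertices of $S$ of degree less than $D$. Leaves can also be added.

\begin{lemma}[{\cite[Section~3]{Mon}}]\label{lem:leaf}
Let $H$ be $m$-joined, and let $S$ be $(D,m)$-extendable with $|S|\le|H|-10Dm$. Then each $v\in V(S)$ with $d_S(v)<D$ has a neighbour $y\notin V(S)$ such that $S+vy$ is $(D,m)$-extendable.
\end{lemma}

We say that a path $Q$ \emph{can be added} to $S$ if its interior avoids $S$ and $S+Q$ is $(D,m)$-extendable.

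\begin{lemma}\label{lem:join}
Let $(H,S)$ be an $m$-state and let $1\le k\le m$. Let $X,Y\subset V(S)$ be disjoint sets of $k$ vertices, all of degree less than $D$ in $S$.
\begin{enumerate}
\item An $(X,Y)$-path of odd length at most $2\log_2(m/k)+5$ can be added to $S$. If $k=1$, we may instead prescribe any length between $2\log_2m+5$ and $m$.
\item Put $z=2k\log_2(em/k)+5k$. If $|S|+z\le10m$, then $k$ disjoint $(X,Y)$-paths can be added, each of odd length at most $2\log_2m+5$, with total length at most $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Using Lemma~\ref{lem:leaf}, attach to each vertex of $X\cup Y$ an edge followed by a complete binary tree of depth $\lceil\log_2(m/k)\rceil$. This takes at most $8m$ vertices and gives at least $m$ leaves on each side. Add an edge between the two sets of leaves, and delete all new vertices outside the resulting path, one leaf at a time. To obtain a longer path when $k=1$, replace one of the initial edges by a path. For (ii), apply (i) repeatedly to the unused vertices of $X$ and $Y$, and note that $\sum_{i\le k}\log_2(m/i)\le k\log_2(em/k)$.
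\end{proof}

The next lemma is a standard way of finding expansion in a joined graph.

\begin{lemma}\label{lem:prune}
Let $F$ be $\mu$-joined, and let $Y_1,Y_2\subset V(F)$ each have at least $20D\mu$ vertices. There is a set $B$ with $|B|<2\mu$ such that $|(\Gamma(U)\cap Y_i)\setminus B|\ge D|U|$ for $i=1,2$ and all $U\subset V(F)\setminus B$ with $|U|\le2\mu$.
\end{lemma}

\begin{proof}
Choose a largest disjoint union $B=B_1\cup B_2$ with $|B_i|<\mu$ and $|(\Gamma(B_i)\cap Y_i)\setminus B|\le D|B_i|$ for $i=1,2$. Suppose that $U$ violates the conclusion for $i$. By maximality, $\mu\le|B_i\cup U|<3\mu$. As $F$ is $\mu$-joined, $B_i\cup U$ has at least $|Y_i|-5\mu>3D\mu$ neighbours in $Y_i\setminus B$, a contradiction.
\end{proof}

An \emph{even tree} is a rooted tree with every edge subdivided once, and its original vertices are called \emph{even}. Deleting any one even vertex leaves a graph with a perfect matching. An \emph{even model} of $F$ in $H$ consists of disjoint even trees $T_x\subset H$ for $x\in V(F)$, together with an edge between even vertices of $T_x$ and $T_y$ for each $xy\in E(F)$. The following lemma supplies joined graphs of any smaller order at a logarithmic cost.

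\begin{lemma}\label{lem:minor}
Let $(H,S)$ be an $m$-state with $|H|\ge Cm$ and $e(H)\le2C\Delta m$. Let $v\in V(S)$ satisfy $d_S(v)<D$, and let $1\le\mu\le m/(200D)$. Then $H-V(S)$ contains an even model of a $\mu$-joined graph $F$ on $200D\mu$ vertices. The model has $O(\mu\log(m/\mu))$ vertices and edges, and its trees have depth $O(\log(m/\mu))$. Moreover, $S$ extends to a $(D,m)$-extendable subgraph whose new vertices are exactly those of the model. In this subgraph the new vertices have degree at most $4$, and the only new edge meeting $S$ is a single edge at $v$.
\end{lemma}

\begin{proof}
Put $k=200D\mu$. By Lemma~\ref{lem:leaf}, we can attach to $v$ a path with $k$ new vertices, and make each of them the root of a once-subdivided complete binary tree with between $2m/\mu$ and $4m/\mu$ leaves. This uses at most $3200Dm$ vertices.

Any $\mu$ of these trees have at least $2m$ leaves in total. As $H$ is $m$-joined, there are at least $m$ edges between the leaves of any two disjoint families of $\mu$ trees. Sample $4C\Delta k$ edges of $H$ independently and uniformly. The probability that we miss all these edges for a given pair of families is at most $e^{-2k}$, and there are at most $4^k$ pairs. Fix a sample that succeeds for every pair. The sampled edges joining leaves of different trees define $F$, where we keep one edge for each adjacent pair of trees. Finally, by deleting leaves, reduce each tree to its root and the paths from the root to the ends of the kept edges.
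\end{proof}

\section{Proofs}

\subsection{Connecting and covering}

We first show that every block contains a subdivided strong expander, to which any sufficiently sparse set can be attached.

\begin{lemma}\label{lem:hub}
Let $R$ be a block of density $\delta\ge2d^{-1/200}$, and let $X\subset V(G)\setminus R$ be $\rho\delta$-sparse. There are an integer $m$ with $\rho\delta n\le m\le n$ and a graph $H$, called a \emph{hub for $X$ in $R$}, with the following properties.
\begin{enumerate}[label=\upshape\textbf{B\arabic*}]
\item $V(H)$ consists of some vertices of $R$ and an independent set of \emph{copies} $x^j$, for $x\in X$ and $r\le j\le2r$.
\item Each edge of $H$ is represented by a path of $G$ between the corresponding vertices. The path has length $j$ if the edge contains a copy $x^j$, and length $r$ otherwise. The interiors of these paths are disjoint subsets of $R\setminus V(H)$.
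\item\label{B3} $H$ is $m$-joined, $|H|\ge Cm$, $e(H)\le2C\Delta m$, and the edgeless graph on the copies is $(D,m)$-extendable.
\end{enumerate}
\end{lemma}

\begin{proof}
Take disjoint blocks $R',V_0\subset R$ of densities $\delta'=\delta/2$ and $\beta\delta'$, and let $m=|V_0|/C$. There are at most $m/2$ copies, as $\rho\ll\beta$. The \emph{sources} are the copies and the vertices of $V_0$. A \emph{walk} from a source has length $j$ if the source is $x^j$, and length $r$ otherwise. Its last step goes to a uniformly random neighbour in $V_0$, and each earlier step goes to a uniformly random neighbour in $R'$. Let $\pi(v,Y)$ be the probability that a walk from $v$ ends in $Y$.

We begin by estimating these probabilities. Let $M=P[R',R']/\delta'$, and let $\Pi$ be the projection onto the constant vectors on $R'$. By~\ref{A1}, the row sums of $M$ are $1\pm\eps$, so $\|M\Pi-\Pi\|\le\eps$. By~\ref{A2}, the matrix $M_0=(I-\Pi)M(I-\Pi)$ has norm at most $1-\gamma/2$. Since $\|M-\Pi-M_0\|\le3\eps$, for $r\le j\le2r$ we get
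\[
\|M^{j-2}-\Pi\|\le(1-\gamma/2)^{r-2}+O(\eps)\le r^{-2}.
\]
For a source $v$ and a set $Y\subset V_0$, define vectors on $R'$ by $f_v(u)=\one[uv\in E(G)]/(\delta'd)$ and $g_Y(u)=d(u,Y)/(\beta\delta'd)$. If walks from $v$ have length $j$, then $\pi(v,Y)=(1\pm O(\eps))f_v^{\mathsf T}M^{j-2}g_Y$. We have $\|f_v\|_1=1\pm\eps$ and $\|g_Y\|_1=(1\pm\eps)|Y|/\beta$. Coordinatewise, $g_Y\le1+\eps$ and, as $X$ is sparse, $\sum_vf_v\le2\beta$. Thus $\|\sum_{v\in U}f_v\|^2\le3\beta|U|$ for every set $U$ of sources, and $\|g_Y\|^2\le2|Y|/\beta$. Summing over the $r+1$ possible lengths gives
\begin{equation}\label{eq:walk}
\frac{|U||Y|}{2Cm}-\frac{\sqrt{|U||Y|}}{100C}\le\sum_{v\in U}\pi(v,Y)\le\frac{2|U||Y|}{Cm}+\frac{\sqrt{|U||Y|}}{100C}.
\end{equation}
The coordinatewise bounds have two further consequences. If we take one walk from each source, then the expected number at a given vertex of $R'$ at a given step is at most $4\beta$. Also, $\sum_v\pi(v,\{y\})\le5$ for each $y\in V_0$.

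Now take $\Delta$ independent walks from each source. We apply Lemma~\ref{lem:lll} with the walks as variables and $x=1/(20C)$. There are three kinds of bad event, and we check that each kind contributes at most $x/3$ to the sum for any given walk.

The first kind is that a walk repeats an interior vertex, or that the interiors of two walks meet. The probabilities of those events that involve a given walk add up to at most $O(1/(\delta d))+16r^2\Delta\beta$, which is small enough.

The second kind is that, for disjoint sets $U,Y\subset V_0$ of size $m/2$, no walk from $U$ ends in $Y$. By~\eqref{eq:walk}, this has probability at most $e^{-\Delta m/(10C)}$. The contribution is at most $4^{Cm}e^{-\Delta m/(20C)}\le x/3$.

The third kind is indexed by a set $U$ of $k\le2m$ sources and a set $Y\subset V_0$ with $|Y|\le2Dk$. The event is that all walks from $U$ end in $Y$, and that they define a connected bipartite graph between disjoint copies of $U$ and $Y$. Fix $k$ and a source $v\in U$, and take a union bound over spanning trees of this bipartite graph, with each edge assigned to a walk. At least $\Delta k/2$ walks from $U$ are not used by the tree. By~\eqref{eq:walk}, their probabilities of ending in $Y$ sum to at most $\Delta k/8$. By the AM--GM inequality, they all end in $Y$ with probability at most $2^{-\Delta k}$. For each value of $|Y|$, a tree rooted at $v$ has at most $4^{3Dk}$ possible shapes, and there are at most $\Delta^{3Dk}$ ways to choose the indices of its walks. Summing the probability of its edges over all placements of its vertices, from the leaves inwards, gives at most $5^{3Dk}$. The contribution is therefore at most
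\[
\sum_{k\ge1}2Dk\,(20\Delta)^{3Dk}\,2^{-\Delta k}e^{2x\Delta k}\le x/3.
\]

Fix walks for which no bad event occurs. Let $H$ be the graph on the sources that joins each source to the ends of its walks, with loops and repeated edges discarded. It is $m$-joined, because every set of $m$ sources has at least $m/2$ vertices in $V_0$. The walks from any set $U$ of at most $2m$ sources have at least $2D|U|$ different ends, since otherwise some component would give an event of the third kind. Hence $|\Gamma(U)\cap V_0|\ge D|U|$, and~\ref{B3} follows.
\end{proof}

In a hub, we can join $x,y\in X$ by a path of $G$ of any prescribed length between $L$ and $m$. To do so, choose $j\in(r,2r]$ congruent to this length modulo $r$, and apply Lemma~\ref{lem:join}(i) to $x^j$ and $y^r$. If $x=y$, the result is a cycle. Repeating this gives the following.

\begin{corollary}\label{cor:connect}
Let $R$ and $X$ be as in Lemma~\ref{lem:hub}. Suppose that we are given pairs of vertices of $X$, in which no vertex occurs more than $400$ times, and lengths that are each at least $L$ and have sum at most $\rho\delta n$. Then the pairs can be joined by paths of these lengths with disjoint interiors in $R$. For a pair of equal vertices, the path is a cycle.
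\end{corollary}

Given a set $E$, an \emph{$(E,h)$-system} on a set $Y\supset E$ is a partition of $Y$ into paths of $G$, each with between $2$ and $h$ vertices, whose set of endpoints is $E$. We will have no control over how these paths pair up the vertices of $E$.

\begin{lemma}\label{lem:cover}
Let $B$ be a block of density $b$, and let $R$ be a disjoint block of density at most $\rho b$. Let $q\ge2$ be an integer with $b/q\ge d^{-1/200}$. There is a $(3b/q)$-sparse set $E\subset B$ such that $B\cup U$ has an $(E,2q)$-system for every $U\subset R$.
\end{lemma}

\begin{proof}
Put $p=b/q$, and split $B$ into $q$ blocks of density $p$. By~\ref{A1}, we can trim them to sets $V_1,\dots,V_q$ of equal size, removing from each only vertices of a sub-block of density $\rho p$. Let $E=V_1\cup V_q$. By splitting $R$ into $q-1$ blocks, partition $U$ together with the trimmed vertices into $5\rho p$-sparse sets $U_1,\dots,U_{q-1}$.

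For $i<q$, consider the bipartite graph between disjoint copies of $V_i\cup U_i$ and $V_{i+1}\cup U_i$ that is given by the edges of $G$ not lying inside $U_i$. A perfect matching in it gives disjoint $(V_i,V_{i+1})$-paths, of length one or two, that cover $V_i\cup U_i\cup V_{i+1}$. Concatenating these over all $i$ would prove the lemma.

It suffices to check Hall's condition for sets of at most $0.6pn$ vertices on either side, and the two sides are symmetric. Suppose that such a set $X\subset V_i\cup U_i$ has neighbourhood $Y$ in $V_{i+1}$, with $|Y|<|X|$. Then~\ref{A1} and Lemma~\ref{lem:mixing} give
\[
(1-2\rho)pd|X|\le e(X\cap V_i,Y)+e(U_i,Y)\le(1-\gamma/6+5\rho)pd|X|,
\]
which is a contradiction.
\end{proof}

\subsection{Set-up and the final absorber}

We prove Theorem~\ref{thm:link} by two arguments. The first assumes $d\ge(\log n)^K$ and uses $\ell=L/\rho^6$. The second works for all $d\ge K$ and uses $\ell=\log n\,(\log\log n)^{30}$. In both cases $1000L\le\ell\le\log^2n$, and we may assume that every prescribed length exceeds $\ell$.

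Fix disjoint blocks $R_0,\dots,R_5$, where $R_i$ has density $\delta_i=(\rho/10)^{6-i}$. Their union has density at most $\rho/9$. For $1\le i\le5$, the set $T\cup R_0\cup\dots\cup R_{i-1}$ is $(\rho\delta_i/2)$-sparse. The vertices of $R_0$ are called \emph{spare}. We will use $O(n/\log n)$ of them in total, and each time we take new ones.

Using spare vertices as intermediate endpoints, break the required paths into paths with between $\ell$ and $2\ell$ interior vertices. Let $T'$ consist of $T$ and these new endpoints. We now have a collection of \emph{requests} $(a_i,b_i,n_i)$, each asking for an $(a_i,b_i)$-path with $n_i\in[\ell,2\ell]$ interior vertices. Each vertex is an endpoint of at most two requests, and $\sum_in_i=n-|T'|$. For a set $I$ of requests, write $n(I)=\sum_{i\in I}n_i$. We say that $I$ \emph{covers} $Y$ if its requests can be met by paths whose interiors partition $Y$. Our goal is to show that the set of all requests covers $V(G)\setminus T'$.

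Both arguments end with the same absorber, which is based on the following template.

\begin{lemma}[{\cite[Lemma~10.7]{Mon}}]\label{lem:template}
For all large $k$, there is a bipartite graph of maximum degree at most $100$ with classes $X$ and $Y\cup Z$, where $|X|=3k$ and $|Y|=|Z|=2k$, such that $X$ has a perfect matching to $Y\cup Z'$ for every $Z'\subset Z$ of size $k$.
\end{lemma}

\begin{lemma}\label{lem:absorb}
Let $W$ be a $(\rho\delta_4/2)$-sparse set of at most $2n/\log^5n$ vertices, disjoint from $T'\cup R_4\cup R_5$, and let $0\le x\le|W|$. Among any $n/\log^3n$ requests we can find a set $I$, together with a set $A\subset R_0\cup R_4\cup R_5$ disjoint from $W$, such that $I$ covers $A\cup U$ for every $U\subset W$ of size $x$. The set $A\cap R_0$ consists of $O(n/\log^5n)$ new spare vertices.
\end{lemma}

\begin{proof}
The usual absorbing gadget is a cycle with long paths as chords, all of which lie on a single path. To keep lengths logarithmic, we share the gadget among many paths. A \emph{gadget} for a vertex $w$ consists of two disjoint cycles
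\[
p_1\,w\,q_1\,p_2\,q_2\cdots p_L\,q_L\qquad\text{and}\qquad p'_1\,q'_1\,p'_2\,q'_2\cdots p'_L\,q'_L,
\]
and disjoint $(q_j,q'_j)$-paths $Q_j$ of length $L$ whose interiors avoid the cycles. When the gadget is \emph{off}, we use the paths $p_jQ_{j-1}p'_j$, with indices taken modulo $L$. When it is \emph{on}, we use $p_1wQ_1p'_1$ and the paths $p_jQ_jp'_j$ for $j\ge2$. In both states the $j$th path joins $p_j$ to $p'_j$, and all vertices other than $w$ are covered. Switching the gadget on covers $w$, lengthens the first path by one, and changes no other length.

Take the template with $k=\lceil2n/\log^5n\rceil$. Identify $W$ with a subset of $Z$. Identify $Y$ and $k-x$ further vertices of $Z$ with spare vertices, and delete the rest of $Z$. For each edge $vw$ of the template with $v\in X$, we build a gadget for $w$. First find all the cycles by Corollary~\ref{cor:connect} in $R_4$, taking each $p'_1$ to be spare.

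Give each $v\in X$ its own request. Its path will run through the first path of each of the at most $100$ gadgets at $v$, and will be one vertex too short when these gadgets are all off. Give every other path of every gadget its own request, to be met with the exact length. As $\ell\ge1000L$, all the connections needed for this can be given length at least $L$. We have used a set $I$ of $O(n/\log^4n)$ requests, so $n(I)=O(n/\log^2n)$. Hence Corollary~\ref{cor:connect} finds these connections and all the paths $Q_j$ in $R_5$. Let $A$ be the set of vertices used outside $T'\cup W$.

Given $U$, the template has a perfect matching between $X$ and the union of $U$ with its spare vertices. Switch on exactly the gadgets corresponding to this matching.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:link} when $d\ge(\log n)^K$}

Put $q=L/\rho^3$, so that $\ell=q/\rho^3$. Let $b_j=2^{-j}/20$ for $j\ge1$, and let $J$ be least with $\rho b_J\le\log^{-5}n$. Outside $W_0:=R_0\cup\dots\cup R_5$, choose disjoint blocks $B_j$ of density $b_j$ for $1\le j<J$, and $W_j$ of density $\rho b_j$ for $1\le j\le J$. The remaining cells form a block $B_0$ of density $b_0\ge1/2$.

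Let $\cI_0$ be the set of all requests. Choose disjoint sets $\cI_1,\dots,\cI_{J-1}$ by placing each request, independently, in $\cI_j$ with probability $3b_j$. The set $T'$ is $2\delta_0$-sparse and $b_jd\ge\log^2n$. By Chernoff's inequality, we may therefore assume that at least half of the requests lie in none of these sets, and that $n(\cI_j)\ge2b_jn$ for $1\le j<J$. We may also assume that, for $0\le j<J$, the endpoints of the requests in $\cI_j$ form a $(\rho^2b_{j+1}/2)$-sparse set. Put $c_j=\lfloor\rho^2b_{j+1}n/4\rfloor$.

\begin{claim}\label{cl:step}
Let $0\le j<J$, $U\subset W_j\setminus T'$ and $I\subset\cI_j$. If $u:=n(I)-|B_j|-|U|$ lies in $[c_j,2c_j]$, then $I$ covers $B_j\cup U\cup U'$ for some $U'\subset W_{j+1}$.
\end{claim}

\begin{proof}
Lemma~\ref{lem:cover} partitions $B_j\cup U$ into $N\le2b_jn/q$ paths with at most $2q$ vertices each, whose endpoints form a $(3b_j/q)$-sparse set. Give each such path $Q$ weight $|Q|+L$. Assign the paths greedily to the requests in $I$, so that request $i$ receives weight at most $n_i-L$. If some path could not be assigned, then every request would have weight more than $n_i-2L-2q$. As $|I|\le2b_jn/\ell$, this would give
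\[
u<NL+(2L+2q)|I|\le10\rho^3b_jn<c_j.
\]
So all the paths are assigned. Each request can now be met by joining its endpoints and its assigned paths in sequence, using connections of suitable lengths that are all at least $L$. Their total length is at most $2u\le\rho^2b_{j+1}n$, and their endpoints form a $\rho^2b_{j+1}$-sparse set. Corollary~\ref{cor:connect} finds them in $W_{j+1}$.
\end{proof}

We now decide in advance the number $x_j$ of vertices that will be left over in $W_j$. Put $x_1=|W_1|-c_0$. For $j=1,\dots,J-1$ in turn, choose $I_j\subset\cI_j$ so that $u_j:=n(I_j)-|B_j|-x_j$ lies in $[c_j,2c_j]$, and put $x_{j+1}=|W_{j+1}|-u_j$. This is possible since $2\ell\le c_j$. Apply Lemma~\ref{lem:absorb} to $W_J$ and $x_J$, using requests not chosen so far, to obtain $I_J$ and $A$. Let $I_0$ be the set of remaining requests, and let $U_0=W_0\setminus(T'\cup A)$. Since $n(\cI_0)=n-|T'|$, counting vertices gives $n(I_0)=|B_0|+|U_0|+c_0$.

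For $j=0,\dots,J-1$, apply Claim~\ref{cl:step} to $U_j$ and $I_j$, and let $U_{j+1}$ be the unused part of $W_{j+1}$. Then $|U_{j+1}|=x_{j+1}$, so the next application is valid. At the end, $I_J$ covers $A\cup U_J$. \qed

\subsection{Proof of Theorem~\ref{thm:link} for all $d\ge K$}

Put $\Lambda=\log\log n$ and $h=\Lambda^{20}\log n$, and recall that $\ell=\Lambda^{30}\log n$. Let $B$ be the block formed by the cells outside $R:=R_0\cup\dots\cup R_5$. Lemma~\ref{lem:cover} with $q=\eta^{-2}$ gives a $3\eta^2$-sparse set $E_0$ such that $B\cup U$ has an $(E_0,h)$-system for every $U\subset R$.

For $i=1,2,3$, let $H_i$ be a hub for $T\cup E_0\cup R_0\cup\dots\cup R_{i-1}$ in $R_i$. In each hub we maintain an extendable subgraph, starting with the edgeless graph on the copies and enlarging it by Lemmas~\ref{lem:join} and~\ref{lem:minor}. Each new structure is thus disjoint from the earlier ones, except at its prescribed endpoints. We identify a subgraph of a hub with the subgraph of $G$ that represents it. Unless an exact length is needed, we reach a vertex $x$ through its copy $x^r$, so that the edges we use are represented by paths of odd length.

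We will use the next two claims for $w=w_j:=2^{-j}\eta n$, as long as $w>n/\log^5n$. In both of them $s=\log(n/w)$. Thus $\log(1/\eta)\le s\le5\Lambda$, and $s$ is much larger than all implicit constants. Each use adds at most $ws^4$ vertices to each extendable subgraph. The total over all $j$ is $O(\eta\log^4(1/\eta))n\le\rho\delta_1n$, so each hub always forms a state. Each vertex takes part in at most ten connections. In Lemma~\ref{lem:minor} we always take $v$ of minimum degree, so all degrees stay well below $D$.

The first claim turns an arbitrary leftover into a few paths with known endpoints.

\begin{claim}\label{cl:sweep}
Let $W\subset R_0\cup R_1$ have at most $w$ vertices. We can find $A\subset R_2\cup R_3$ with $w\le|A|\le ws^4$, and $E\subset A\cap R_2$ with $|E|\le w/s^5$, such that $A\cup U$ has an $(E,h)$-system for every $U\subset W$.
\end{claim}

\begin{proof}
Let $q=\lceil s^8\rceil$ and $\mu=\lceil w/q\rceil$. Split $W$ into $q$ parts of size at most $\mu$. For each part $W'$ we first find disjoint sets $A^-,A^+\subset R_2$ of equal size, between $\mu$ and $O(\mu s)$, with the following property.
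\begin{enumerate}[label=\upshape\textbf{C}]
\item\label{C} For every $U\subset W'$, the set $A^-\cup A^+\cup U$ can be partitioned into $(A^-,A^+)$-paths, each of which is an edge or has a single interior vertex, lying in $U$.
\end{enumerate}

Apply Lemma~\ref{lem:minor} in $H_2$ to obtain an even model of a $\mu$-joined graph $F$. Apply Lemma~\ref{lem:prune} to two disjoint sets of $20D\mu$ vertices of $F$, delete the resulting exceptional set, and let $Y_1,Y_2$ be what remains of these two sets. Add fewer than $2\mu$ other vertices to one of them so that $|Y_1|=|Y_2|$. Choose two further disjoint sets $X_1,X_2$ of size $|W'|$.

Whenever $X'_1\subset X_1$ and $X'_2\subset X_2$ have equal size, $F$ has a perfect matching between $Y_1\cup X'_1$ and $Y_2\cup X'_2$. Indeed, sets of at most $\mu$ vertices on either side satisfy Hall's condition by Lemma~\ref{lem:prune}, while larger sets are adjacent to all but fewer than $\mu$ vertices of the other side.

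Keep only the part of the model that represents the bipartite graph $F[Y_1\cup X_1,Y_2\cup X_2]$. For $i=1,2$, use Lemma~\ref{lem:join}(ii) in $H_2$ to join $W'$ by disjoint odd paths to the roots of the trees of $X_i$. Say that $v\in W'$ is joined to the tree of $x_i(v)$. The resulting subgraph of $G$ has $O(\mu s)$ vertices, and it becomes bipartite if each $v\in W'$ is split into two leaves. Let $A^-$ and $A^+$ be its two classes with these leaves removed, where the even vertices of the trees of $Y_1\cup X_1$ lie in $A^-$ and those of $Y_2\cup X_2$ lie in $A^+$. Each $v\in W'$ has one neighbour in each class.

Given $U\subset W'$, take a perfect matching in $F$ as above, with $X'_i=X_i\setminus x_i(U)$. Select the edges of the model that represent this matching, and select both paths at each $v\in U$. Each tree now has exactly one even vertex that is an end of a selected edge or path. Also select a perfect matching of the rest of each tree. Recall that all edges of the model, and all paths from $W'$, are odd paths in $G$. On the selected ones take the perfect matching of the whole path, and on the others take the perfect matching of the interior. The chosen edges of $G$ cover each vertex of $A^-\cup A^+$ once, each vertex of $U$ twice, and nothing else. This proves~\ref{C}, and the case $U=\emptyset$ shows that $|A^-|=|A^+|$.

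Number the resulting pairs $(A_i^-,A_i^+)$, $1\le i\le q$, in order of increasing size. For each $i<q$, use Lemma~\ref{lem:join}(ii) in $H_3$ to join all of $A_i^+$ to a subset of $A_{i+1}^-$. Let $A$ consist of all the sets $A_i^\pm$ and these connections. Then $w\le|A|=O(q\mu s^2)\le ws^4$. Let $E$ be the set of vertices of the sets $A_i^\pm$ that are not the end of a connection. Then $|E|=2|A_q^+|=O(\mu s)\le w/s^5$.

For $U\subset W$, combine the connections with the paths given by~\ref{C}. Each component visits the pairs in increasing order, so it is a path, and it has $O(q\log n)\le h$ vertices. These paths form the required system.
\end{proof}

The second claim covers such a system by requests, and leaves a smaller leftover.

\begin{claim}\label{cl:route}
Let $E\subset E_0\cup R_2$ have at most $w/s^5$ vertices, and let $\cI$ be a set of requests with $w\le n(\cI)\le w\Lambda^6$. We can find $W\subset R_0\cup R_1$ with $2w/s\le|W|\le w/2$, and $A'\subset R_3$ with $|A'|\le w/s$, such that the following holds. Suppose that $Y$ is disjoint from $T'\cup W\cup A'$ and has an $(E,h)$-system, and that $I\subset\cI$ satisfies
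\[
n(I)\ge n(\cI)/4\qquad\text{and}\qquad w/s\le n(I)-|Y|-|A'|\le2w/s.
\]
Then $I$ covers $Y\cup A'\cup U'$ for some $U'\subset W$.
\end{claim}

\begin{proof}
Put $\mu=w/s^4$ and $\theta=w/(s\cdot n(\cI))$. Note that $\ell\ge\theta\ell\ge\Lambda^{22}\log n$.

\medskip\noindent\textit{Step 1. Building the reservoir.}
Apply Lemma~\ref{lem:minor} in $H_1$ to obtain a model of a $\mu$-joined graph $F$. In $G$ this model has $O(\mu s)\le w/s^2$ vertices. Set aside $3\mu$ vertices of $F$, apply Lemma~\ref{lem:prune} with $Y_1=Y_2$ equal to the set of all other vertices, and delete the exceptional set from $F$. At least $\mu$ of the vertices set aside remain, and we call them \emph{ports}. Together with the edgeless graph on the ports, $F$ is a $\mu$-state. We identify each port with the root of its tree. Disjoint paths between ports in $F$ give disjoint paths in $G$ inside the model, which are longer by a factor of $O(s)$.

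Using Lemma~\ref{lem:join}(ii) in $H_3$, join the vertices of $E$ to distinct ports. Let $A'$ be the union of the interiors of these paths, so that $|A'|=O(w/s^4)$.

For each $i\in\cI$ we next build an \emph{adjuster}, a device in the spirit of~\cite{LM}. Let $k$ be least with $2^k>20\theta\ell$, so $k=O(\Lambda)$. Put $z_0=a_i$ and take spare vertices $z_1,\dots,z_k$. For $0\le e<k$, use $H_1$ to join $z_e$ to $z_{e+1}$ by two paths of $G$, of lengths $L$ and $L+2^e$. Again in $H_1$, join $z_k$ and $b_i$ to two new ports by paths of length $O(\log n)$. There are enough ports, since $|E|+2|\cI|\le\mu$. The shortest route through the adjuster has length $O(\Lambda\log n)$, and it can be lengthened by any integer between $0$ and $20\theta\ell$.

Each adjuster, with its two connections to ports, has between $20\theta\ell$ and $41\theta\ell$ new vertices. Together they have between $10w/s$ and $41w/s$. Let $W$ consist of these vertices and the vertices of the model. It has the required size.

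\medskip\noindent\textit{Step 2. Merging short paths.}
Now let $Y$ and $I$ be given. Extend the paths of the system on $Y$ through $A'$ to their ports, and call the resulting paths \emph{chains}. A chain is \emph{short} if it has fewer than $h$ vertices.

While there are $k\ge2$ short chains, pick one end of each, and form two disjoint sets of $\lfloor k/2\rfloor$ of these ends. By Lemma~\ref{lem:join}(i) in $F$, we can merge two short chains using a path of $F$ of length at most $2\log_2(3\mu/k)+5$. The number $k$ decreases at each step and is initially at most $\mu/s$. So we use $O((\mu/s)\log s)\le\mu$ vertices of $F$ in total. When we stop, at most one chain is short, and every chain has at most $3h$ vertices.

\medskip\noindent\textit{Step 3. Meeting the requests.}
The chains consist of $Y\cup A'$ and at most $w/s^2$ vertices of the model. Hence they have $n(I)-u$ vertices in total, where $w/(2s)\le u\le2w/s$. For $i\in I$, put $u_i=un_i/n(I)$, so that $\theta\ell/2\le u_i\le16\theta\ell$. List the chains and cut the list into consecutive groups, one for each $i\in I$, so that the group of $i$ has $n_i-u_i\pm6h$ vertices. Each group has $O(\ell/h)=O(\Lambda^{10})$ chains.

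For each $i$, join its first port, its chains and its second port in sequence, using Lemma~\ref{lem:join}(i) in $F$ for one pair of ports at a time. Altogether this takes $O(n(\cI)\log n/h)=O(w/\Lambda^{14})\le\mu$ further vertices of $F$, so $F$ always forms a state. Each of these connections has length $O(\Lambda\log n)$ in $G$.

Taking the shortest route through the adjuster, we now have an $(a_i,b_i)$-path that is too short by
\[
u_i\pm6h-O(\Lambda^{11}\log n)
\]
vertices. As $\theta\ell\ge\Lambda^2h$, this number lies between $0$ and $20\theta\ell$. The adjuster makes up the difference exactly.
\end{proof}

We now put the pieces together. Let $J$ be least with $w_J\le n/\log^5n$, write $s_j=\log(n/w_j)$, and let $\cI_0$ be the set of all requests. Apply Claim~\ref{cl:route} with $w_0$, $E_0$ and $\cI_0$, obtaining sets $W_1$ and $A'_0$. Put $x_1=|W_1|-\lceil w_0/s_0\rceil$.

For $j=1,\dots,J-1$, suppose that we have $W_j$ with $|W_j|\le w_j$ and an integer $0\le x_j\le|W_j|$. Do the following.
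\begin{itemize}
\item Apply Claim~\ref{cl:sweep} with $w_j$ and $W_j$, obtaining $A_j$ and $E_j$. Put $M_j=|A_j|+x_j$, so that $w_j\le M_j\le2w_js_j^4$.
\item Choose a set $\cI_j$ of requests, disjoint from $\cI_1,\dots,\cI_{j-1}$, with $2M_j\le n(\cI_j)\le3M_j$. Apply Claim~\ref{cl:route} with $w_j$, $E_j$ and $\cI_j$, obtaining $W_{j+1}$ and $A'_j$.
\item Choose $I_j\subset\cI_j$ so that $u_j:=n(I_j)-M_j-|A'_j|$ lies in $[w_j/s_j,2w_j/s_j]$. This is possible since $2\ell\le w_j/s_j$. Put $x_{j+1}=|W_{j+1}|-u_j$.
\end{itemize}
There are enough requests for this, because $\sum_j3M_j\le n/10$. Next, apply Lemma~\ref{lem:absorb} to $W_J$ and $x_J$, using requests outside $\cI_1\cup\dots\cup\cI_{J-1}$, to obtain $I_J$ and $A_J$.

Let $I_0$ consist of the requests outside $I_1\cup\dots\cup I_J$, so that $n(I_0)\ge n/2$. The sets $T'$, $W_j$, $A_j$ and $A'_j$ are all disjoint. Let $U_0$ be the set of vertices of $R$ that lie in none of them. By our choices,
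\[
\sum_{j=1}^Jn(I_j)=x_1+\sum_{j=2}^J|W_j|+\sum_{j=1}^J|A_j|+\sum_{j=1}^{J-1}|A'_j|.
\]
Since $n(\cI_0)=n-|T'|$, it follows that $n(I_0)=|B\cup U_0|+|A'_0|+\lceil w_0/s_0\rceil$.

The set $B\cup U_0$ has an $(E_0,h)$-system. So, by Claim~\ref{cl:route}, $I_0$ covers $B\cup U_0\cup A'_0\cup(W_1\setminus U_1)$ for some $U_1\subset W_1$, which must have size $x_1$. Inductively, suppose that $1\le j<J$ and that $U_j\subset W_j$ has size $x_j$. By Claim~\ref{cl:sweep}, $A_j\cup U_j$ has an $(E_j,h)$-system. Hence $I_j$ covers $A_j\cup U_j\cup A'_j\cup(W_{j+1}\setminus U_{j+1})$ for some $U_{j+1}\subset W_{j+1}$ of size $x_{j+1}$. Finally, $I_J$ covers $A_J\cup U_J$. The covered sets partition $V(G)\setminus T'$, as required. \qed

\subsection{Proofs of Theorems~\ref{thm:subdivision} and~\ref{thm:clique}}\label{sec:deduce}

\begin{proof}[Proof of Theorem~\ref{thm:subdivision}]
Let $K_0$ be the constant from the proof of Theorem~\ref{thm:link}, and let $K$ be much larger. By Lemma~\ref{lem:cells} with $T=\emptyset$, there is a set $U$ in which every vertex of $G$ has between $d/(3K_0)$ and $d/K_0$ neighbours.

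For each $v\in V(H)$, we choose a star in $G[U]$ with $d_H(v)$ leaves, keeping the stars disjoint. They have at most $4e(H)=O(n/\log n)$ vertices in total. Hence the unused part of $G[U]$ always has average degree at least $d/(4K_0)\ge d/K$, and the stars can be chosen greedily.

Let $T$ be the union of the stars, which is $(1/K_0)$-sparse. Pair up their leaves according to the edges of $H$. Now apply Theorem~\ref{thm:link}, with each prescribed length reduced by two.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clique}]
Let $K$ be given by Theorem~\ref{thm:subdivision}, and choose $1/d_0\ll c\ll1/K$. In the nearly-balanced $K_t$-subdivision on $n$ vertices, every branch path has length at least $n/t^2$. If $d\ge(\log n)^K$, then $n/t^2\ge c^{-2}\log n\ge\ell_K(n,d)$. Otherwise $t\le(\log n)^K$, and again $n/t^2\ge\ell_K(n,d)$, because $n>d_0$. As $t\le d/K$, Theorem~\ref{thm:subdivision} applies.
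\end{proof}

\section{Concluding remarks}

The factor $(\log\log n)^{30}$ has no effect on Theorem~\ref{thm:clique}, but it leaves Theorems~\ref{thm:subdivision} and~\ref{thm:link} slightly short of the natural bound when the degree is small. We did not optimise the exponent. Some loss is built into our argument, since each step through a reservoir of density $1/\log n$ costs about $\log\log n$ vertices of $G$.

\begin{question}
Does Theorem~\ref{thm:link} hold with $K\log n$ in place of $\ell_K(n,d)$ for all $d\ge K$?
\end{question}

Our proof uses the spectrum mainly to find a subdivided expander with linearly many edges (Lemma~\ref{lem:hub}), and this bound on the number of edges is what Lemma~\ref{lem:minor} needs. It would be interesting to know whether spanning linkages of length $O(\log n)$ also exist in the $C$-expanders of~\cite{DMMPS}, which need not be regular.

\end{document}
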